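# Minami estimates and Poisson statistics at the spectral edges of the Anderson model in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We improve the enhanced Minami estimate of Germinet and Klopp at spectral edges, replacing its factor $|I||\Lambda|$ by $|I||\Lambda|^\varepsilon$. We then remove the lower bound on the integrated density of states from their Poisson limit theorem. The unfolded eigenvalues are thus asymptotically Poisson at every localized energy, including band edges in all dimensions. At the bottom of the spectrum of the nearest-neighbour model, we prove a two-eigenvalue bound of optimal order and the Poisson limit for every bounded non-constant i.i.d. potential, including Bernoulli potentials.

## 1. Introduction

### 1.1 Setting

Let $H=H_0+V$ on $\ell^2(\mathbb Z^d)$. The values $V(x)=\omega_x$ are i.i.d. with a law $\mu$ that is not a point mass. The operator $H_0$ is convolution with a sequence satisfying $h_{-k}=\overline{h_k}$ and $|h_k|\le Ce^{-c|k|}$. Its symbol $h$ is assumed non-constant, with range $[h_-,h_+]$.

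Let $H_L$ be the operator with periodic boundary conditions on $T_L=(\mathbb Z/L\mathbb Z)^d$, and put $X_L(I)=\operatorname{tr}\mathbf 1_I(H_L)$. Distances are taken in the sup norm, periodically on tori. We use two hypotheses.

**(D)** The law $\mu$ has a bounded density $g$.

**(Loc)** on an open interval $J$: for all $L$, all $x,y\in T_L$ and all Borel functions $f$ with $|f|\le\mathbf 1_J$,
$$\mathbb E|\langle\delta_x,f(H_L)\delta_y\rangle|\le Ce^{-c|x-y|}.$$

These are the hypotheses of [GK]. In particular, (Loc) is the description of the localized region in [GK, Theorem 4.1(7)]. As recalled in [GK, §2], that region includes the energies near the spectral edges.

We use the following standard facts, valid under (D) and also for $H_0=-\Delta$ with bounded potential (see [GK, Ki]). The almost sure spectrum is $\Sigma=\operatorname{supp}\mu+[h_-,h_+]$. The density of states measure $N(I)=\lim L^{-d}\mathbb EX_L(I)$ has no atoms and has support $\Sigma$. We write $N(E)=N((-\infty,E])$.

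### 1.2 Previous results

Poisson statistics in the localized regime go back to Molchanov [Mo] and Minami [Mi]. Under (D) and (Loc), and for $N(I)\ge Ce^{-cL^\xi}$ with $\xi<1$, Germinet and Klopp [GK, Theorem 2.1] proved
$$\mathbb EX_L(I)\le 2N(I)L^d,\qquad \mathbb E[X_L(I)(X_L(I)-1)]\le C\,|I|L^d\cdot N(I)L^d. \tag{1.1}$$
They deduced [GK, Theorem 2.2] that the unfolded eigenvalues near $E_0$ are asymptotically Poisson, provided that
$$|N(E)-N(E_0)|\ge \exp(-|E-E_0|^{-\rho})\quad\text{for $E\in\Sigma$ near $E_0$, with some }\rho<1/d. \tag{1.2}$$

For $H_0=-\Delta$, Lifshitz tails violate (1.2) at the edges whenever $d\ge2$. The condition also fails for $d=1$ if $\mu$ has sufficiently thin tails. Astrauskas [As, §1.2] lists Poisson convergence of the extreme eigenvalues for bounded potentials in $d\ge2$ as an open problem.

The closest other results that I know are these.

- Biskup and König [BiK] proved Poisson edge statistics for unbounded potentials with doubly exponential tails. Heavier tails are surveyed in [As].
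- Sznitman [Sz] proved a deconcentration estimate and a lower bound on the spectral gap in the Kac–Luttinger model.
- Han [Ha] proved the unfolded Poisson limit for every bounded non-constant i.i.d. potential in $d=1$, at energies in the interior of $\Sigma$.
- Li, Liu and Zhang [LLZ] proved localization near the edge for Bernoulli potentials in every dimension $d\ge2$, following Ding–Smart ($d=2$) and Li–Zhang ($d=3$).
- Hislop and Müller [HM] proved positivity of the density of states when $g$ is bounded away from zero on its support.

### 1.3 New results

Call $E_0\in\Sigma$ a **threshold** if $\mu((E_0-h_+,E_0-h_-))=0$. Every point of $\partial\Sigma$, including every internal band edge, is a threshold.

**Theorem 1.** Assume (D). For every $\varepsilon>0$ there is $C_\varepsilon$ with the following property. If the interval $I$ contains a threshold, $L\ge C_\varepsilon$ and $C_\varepsilon|I|L^\varepsilon\le1$, then
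$$\mathbb E[X_L(I)(X_L(I)-1)]\le C_\varepsilon\,|I|L^\varepsilon\cdot\mathbb EX_L(I).$$

Thus the factor $|I|L^d$ in (1.1) improves to $|I|L^\varepsilon$ at the edges. Theorem 1 itself does not require localization.

**Theorem 2.** Assume (D). Let $E_0\in\Sigma$, and assume (Loc) on a neighbourhood of $E_0$. Let $J_0=\Sigma\cap[E_0-r_0,E_0+r_0]$, with $r_0>0$ fixed and small. As $L\to\infty$, the point process
$$\sum_{\lambda\in\sigma(H_L)\cap J_0}\delta_{L^d(N(\lambda)-N(E_0))}$$
converges in law to the Poisson process of intensity one on $S$. Here $S=\mathbb R$ if $E_0$ is interior to $\Sigma$, $S=\mathbb R_+$ at a lower edge, and $S=\mathbb R_-$ at an upper edge.

Eigenvalues are always counted with multiplicity. Theorem 2 is [GK, Theorem 2.2] with hypothesis (1.2) deleted. The restriction to $J_0$ only serves to discard the eigenvalues on the other side of a gap.

The third theorem assumes neither (D) nor (Loc). For a finite set $U$, let $\lambda_1(U)\le\lambda_2(U)\le\cdots$ be the eigenvalues of the compression $H_U$ of $H$ to $\ell^2(U)$. Let $Q_n$ be a cube of $n^d$ sites.

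**Theorem 3.** Let $d\ge1$ and $H_0=-\Delta$. Let $\mu$ be any compactly supported law that is not a point mass.

1. For all $n\ge2$ and all $E$,
$$\mathbb P(\lambda_2(Q_n)\le E)\le\mathbb P(\lambda_1(Q_n)\le E)^2\le\big((n+1)^dN(E)\big)^2 .$$
2. The process $\sum_{\lambda\in\sigma(H_L)}\delta_{L^dN(\lambda)}$ converges in law to the Poisson process of intensity one on $\mathbb R_+$. The same holds for $H_{Q_L}$.

In particular, $L^dN(\lambda_1(Q_L))$ is asymptotically exponential with mean one. Part 2 shows that the quadratic bound in part 1 is optimal up to a factor of 2. For $H_{Q_L}$, the top of the spectrum follows by conjugating with $(-1)^{x_1+\dots+x_d}$.

Theorems 1, 2 and 3 are proved in Sections 2, 4 and 5. The constants $c,C>0$ may change from line to line.

## 2. The Minami estimate at a threshold

### 2.1 An uncertainty principle

The symbol $h$ is real analytic and non-constant. So at each point some directional derivative of positive order is nonzero. On an interval, $|f^{(k)}|\ge c$ implies $|\{|f|\le s\}|\le Cs^{1/k}$ (see [CCW]). By Fubini's theorem and compactness, there is therefore $\kappa\in(0,1]$ with $|\{|h-e|\le s\}|\le Cs^{2\kappa}$ for all $e\in\mathbb R$ and $s>0$. Fourier inversion and Cauchy–Schwarz give
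$$\|\phi\|_\infty\le Cs^\kappa\|\phi\|+\|\mathbf 1_{\{|H_0-e|>s\}}\phi\|,\qquad\phi\in\ell^2(\mathbb Z^d). \tag{2.1}$$
The last term is at most $s^{-1}\|(H_0-e)\phi\|$, and also at most $s^{-1/2}\langle\phi,|H_0-e|\phi\rangle^{1/2}$.

On $\mathbb Z^d$ or on a torus, define the nonnegative forms
$$q_-(\phi)=\langle\phi,(H_0-h_-)\phi\rangle,\qquad q_+(\phi)=\langle\phi,(h_+-H_0)\phi\rangle .$$

**Lemma 2.1.** For every integer $K\ge1$ there are $R$ and $c_K>0$ such that the following holds for $L>R$. If $Z\subset T_L$ has fewer than $K$ points in each cube of side $R$, then
$$q_\pm(\phi)+\|\mathbf 1_{Z^c}\phi\|^2\ge c_K\|\phi\|^2\qquad\text{for all }\phi\in\ell^2(T_L).$$

*Proof.* First let $\phi$ be supported in one cube of side $R$, regarded as a subset of $\mathbb Z^d$. By (2.1),
$$\|\mathbf 1_Z\phi\|^2\le K\|\phi\|_\infty^2\le CKs^{2\kappa}\|\phi\|^2+2Ks^{-1}q_\pm(\phi).$$
Choose $s$ with $CKs^{2\kappa}\le\frac12$. This gives the claimed inequality for the forms on $\mathbb Z^d$, with a constant $2c_K$ independent of $R$.

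For general $\phi$, apply this to $\mathbf 1_Q\phi$, sum over the $L^d$ cubes $Q$ of side $R$, and divide by $R^d$. We obtain the inequality on $T_L$ with constant $2c_K$, but with $h_k$ replaced by $h_k\prod_i(1-|k_i|/R)_+$. This replacement changes the operator by at most $(d/R)\sum_k|k||h_k|$ in norm, which is below $c_K$ for large $R$. ∎

### 2.2 Resampling

Fix a site $x$. Suppose $Y,Y'\ge0$ satisfy $Y(\omega)\le Y'(\omega')$ whenever $\omega$ and $\omega'$ agree off $x$. Then $Y$ is bounded by the average of $Y'$ over $\omega_x$. Hence, for any Borel set $W$,
$$\mathbb E[Y\mathbf 1_{\{\omega_x\in W\}}]\le\mu(W)\,\mathbb EY'. \tag{2.2}$$

By rank-one interlacing, changing one variable changes $X_L(I)$ by at most one. This use of interlacing comes from Combes, Germinet and Klein [CGK]. We combine it with a random choice of the site to be resampled. The weights for that choice are modelled on the exponential mechanism of McSherry and Talwar [MT].

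**Proposition 2.2.** Assume (D), and let $K,R,c_K$ be as in Lemma 2.1. Let $L>R$, $a\le b$ and $0<\delta\le c_K/2$. Let $I\subset[a-\delta,b+\delta]$ be an interval and put $X=X_L(I)$. There is a constant $C_K$, depending only on $K$ and the model, such that if
$$\vartheta:=L^d\mu((a-h_+,b-h_-))+C_K\,\delta L^{d/K}\le\tfrac12,$$
then $\mathbb E[X(X-1)]\le4\vartheta\,\mathbb EX$.

*Proof.* Put $W_0=(a-h_+,b-h_-)$ and $\eta=2\delta/c_K\le1$. Let $W_1$ be the set of points outside $W_0$ at distance at most $\eta$ from it. Then $\mu(W_1)\le2\eta\|g\|_\infty$. Put $Z=\{x:\omega_x\in W_1\}$, and let $n_Q=|Z\cap Q|$ for each cube $Q$ of side $R$.

*Claim: if $X\ge1$, then some $\omega_x\in W_0$ or some $n_Q\ge K$.*

Suppose not. Let $H_L\psi=\lambda\psi$ with $\|\psi\|=1$ and $\lambda\in I$. Choose $E\in[a,b]$ with $|E-\lambda|\le\delta$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ is supported on $\{x:\omega_x\ge b-h_-\}$ and $\psi_2$ on $\{x:\omega_x\le a-h_+\}$. Then
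$$\begin{aligned}
\delta&\ge\operatorname{Re}\langle\psi_1-\psi_2,(H_L-E)\psi\rangle\\
&=\langle\psi_1,(H_L-E)\psi_1\rangle+\langle\psi_2,(E-H_L)\psi_2\rangle\\
&\ge q_-(\psi_1)+q_+(\psi_2)+\eta\|\mathbf 1_{Z^c}\psi\|^2\ \ge\ \eta c_K=2\delta,
\end{aligned}$$
where the last inequality is Lemma 2.1. This contradiction proves the claim.

Now set
$$\Gamma=L^{d/K},\qquad\pi_Q=\Gamma^{n_Q}\Big/\sum_{Q'}\Gamma^{n_{Q'}} .$$
Changing one variable moves all the $n_Q$ in the same direction, each by at most one. So it changes each $\pi_Q$ by a factor of at most $\Gamma$.

The cubes with $n_Q=0$ contribute at most $L^d=\Gamma^K$ to the denominator. Hence $\sum_Q\pi_Qn_Q\ge\frac12$ whenever some $n_Q\ge K$. By the claim,
$$X(X-1)\le X(X-1)\Big(\sum_x\mathbf 1_{\{\omega_x\in W_0\}}+2\sum_Q\sum_{x\in Q}\pi_Q\mathbf 1_{\{\omega_x\in W_1\}}\Big).$$

Apply (2.2) to each term, with $Y'=(X+1)X$ in the first sum and $Y'=\Gamma\pi_Q(X+1)X$ in the second. Since $\sum_Q\pi_Q=1$,
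$$\mathbb E[X(X-1)]\le\big(L^d\mu(W_0)+2R^d\Gamma\mu(W_1)\big)\mathbb E[(X+1)X]\le\vartheta\big(\mathbb E[X(X-1)]+2\mathbb EX\big),$$
with $C_K=8R^d\|g\|_\infty/c_K$. Rearranging finishes the proof. ∎

**Proof of Theorem 1.** Let $a=b$ be the threshold in $I$, and take $\delta=|I|$ and $K\ge d/\varepsilon$. The first term of $\vartheta$ vanishes, so Proposition 2.2 gives the result. ∎

## 3. Locality and lower bounds

Assume (D) throughout this section. We use the standard spectral averaging bound (see [CGK])
$$\int\langle\delta_x,\mathbf 1_I(H_L)\delta_x\rangle\,d\mu(\omega_x)\le C|I|. \tag{3.1}$$

**Lemma 3.1.** Assume (Loc) on $J$, and let $J'\subset J$ be a compact interval. Suppose that two tori $T_L$ and $T_{L'}$ share a cube of radius $\rho$ centred at $x$, with the same potential on that cube. Then, for all intervals $I\subset J'$,
$$\mathbb E\big|\langle\delta_x,\mathbf 1_I(H_L)\delta_x\rangle-\langle\delta_x,\mathbf 1_I(H_{L'})\delta_x\rangle\big|\le Ce^{-c\rho}.$$
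Consequently,
$$|L^{-d}\mathbb EX_L(I)-N(I)|\le Ce^{-cL}. \tag{3.2}$$

*Proof.* Let $P=\mathbf 1_J(H_L)$ and $P'=\mathbf 1_J(H_{L'})$. Let $\chi:\ell^2(T_L)\to\ell^2(T_{L'})$ be restriction to the common cube followed by extension by zero.

The potentials cancel in $A=H_{L'}\chi-\chi H_L$, so $A$ is deterministic and uniformly bounded. Moreover $\|A\delta_y\|+\|A^*\delta_y\|\le Ce^{-c\rho}$ when $|y-x|\le\rho/2$. Thus (Loc) gives, uniformly in $s$,
$$\mathbb E\|Ae^{isH_L}P\delta_x\|+\mathbb E\|A^*e^{isH_{L'}}P'\delta_x\|\le Ce^{-c\rho}.$$

Let $f$ be a mollification of $\mathbf 1_I$ at a small scale $\sigma$, so that $\operatorname{supp}f\subset J$ and $\int|t\hat f(t)|\,dt\le C\sigma^{-2}$. Put $D=f(H_{L'})\chi-\chi f(H_L)$. Since $(1-P')D(1-P)=0$,
$$|\langle\delta_x,D\delta_x\rangle|\le\|DP\delta_x\|+\|D^*P'\delta_x\|.$$
Duhamel's formula
$$e^{itH_{L'}}\chi-\chi e^{itH_L}=i\int_0^te^{i(t-s)H_{L'}}Ae^{isH_L}\,ds$$
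bounds the expectation of the right side by $C\sigma^{-2}e^{-c\rho}$. By (3.1), replacing $f$ by $\mathbf 1_I$ costs at most $C\sigma$. Taking $\sigma=e^{-c\rho/3}$ proves the first assertion for large $\rho$. For bounded $\rho$ it is trivial.

For (3.2), take $\rho=\lfloor(L-1)/2\rfloor$, use translation invariance as in [GK], and let $L'\to\infty$. ∎

We need two lower bounds on the probability of finding an eigenvalue. The first is the usual Lifshitz bound. For $v\in\mathbb R$, $e\in[h_-,h_+]$, $0<\gamma<1$ and $L\ge C/\gamma$,
$$\mathbb P\big(\operatorname{dist}(v+e,\sigma(H_L))\le2\gamma\big)\ge\mu([v-\gamma,v+\gamma])^{C\gamma^{-d}}. \tag{3.3}$$
Indeed, a plane wave of energy $e$ times a tent function on a cube of side $C/\gamma$ gives $\phi$ with $\|(H_0-e)\phi\|\le\gamma\|\phi\|$. It then suffices that $|\omega_x-v|\le\gamma$ on this cube.

The second bound is much stronger, but holds only away from thresholds. It needs no regularity of $g$.

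**Lemma 3.2.** Suppose $E_0\in\Sigma$ is not a threshold. There is $r_0>0$ such that, for every $M$ and all integers $R\ge R_0(M)$,
$$\mathbb P\big(\operatorname{dist}(E,\sigma(H_L))\le R^{-M}\big)\ge e^{-R^{d+1}}\qquad\text{whenever }|E-E_0|\le r_0,\ L\ge R^2 .$$

*Proof.* Choose $c_0>0$ and a Lebesgue density point $v$ of $G=\{g\ge c_0\}$ such that $E_0-v\in(h_-,h_+)$. Choose $r_0$ so that $E-v$ stays in a compact subset of $(h_-,h_+)$. Put
$$u=R^{-1/(4d)},\qquad\tau=u^{\kappa/2},\qquad u_j=\tau^{j-1}u.$$
Fix $n$, independent of $R$, such that $u_n\le R^{-M}/2$. Let $B_1\subset\dots\subset B_n$ be concentric cubes of radii $R,2R,\dots,nR$. Call a configuration *admissible* if its values on $B_n$ lie in $[v,v+3u]$.

Delete the hopping terms with $|k|>\sqrt R$. This changes the symbol and all eigenvalues by $O(e^{-c\sqrt R})$. Let $\lambda_k(\omega)$ be the ordered eigenvalues of the resulting operator on $T_L$.

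*Step 1. If $\omega_x\in[v,v+u/8]$ on $B_1$, then $\lambda_k(\omega)\le E<\lambda_k(\omega+u\mathbf 1_{B_1})$ for some $k$.*

Up to a perturbation of rank $O(R^{d-1/2})$, the operator is the direct sum of the periodic operator on $B_1$ and an operator on the complement. The symbol $h$ is Lipschitz and takes the value $E-v-u/2$. So the free periodic operator on $B_1$ has at least $c(uR)^d=cR^{d-1/4}$ eigenvalues in $[E-v-3u/4,\,E-v-u/4]$.

The corresponding eigenvalues lie below $E$ for the potential $\omega$, and above $E$ for the potential $\omega+u$. Hence the counting function of the full operator at $E$ drops by at least $cR^{d-1/4}-CR^{d-1/2}>0$.

*Step 2. Let $j<n$, $x\in B_j$ and $w>0$. If both configurations below are admissible, then for every $k$,*
$$\lambda_k(\omega+w\delta_x)\le\lambda_k(\omega+\tau w\mathbf 1_{B_{j+1}}). \tag{3.4}$$

Let $\psi$ be an eigenvector, with eigenvalue $\lambda$, for any admissible configuration. Put $\phi(y)=(1-2|y-x|/R)_+\psi(y)$, regarded as a function on $\mathbb Z^d$. The commutator of the hopping with the cutoff has norm $O(1/R)$, and the hopping has range $\sqrt R$. Therefore
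$$\|(H_0+v-\lambda)\phi\|\le Cu\|\mathbf 1_{B_{j+1}}\psi\|.$$
Applying (2.1) with $s=\sqrt u$ gives, for large $R$,
$$|\psi(x)|^2\le Cu^\kappa\|\mathbf 1_{B_{j+1}}\psi\|^2\le\tau\|\mathbf 1_{B_{j+1}}\psi\|^2.$$

The segment joining the two configurations in (3.4) consists of admissible configurations. Along it, each analytic eigenvalue branch has derivative $w(\tau\|\mathbf 1_{B_{j+1}}\psi\|^2-|\psi(x)|^2)\ge0$, where $\psi$ is its normalized eigenvector. This proves (3.4).

*Step 3. Successive approximation.*

Start from any $\omega^1$ with values in $[v,v+u/8]$ on $B_n$, and take $k$ from Step 1. Suppose that
$$\lambda_k(\omega^j)\le E<\lambda_k(\omega^j+u_j\mathbf 1_{B_j}).$$
Add $u_j$ at the sites of $B_j$ one at a time, and stop just before $\lambda_k$ exceeds $E$. This gives $\omega^{j+1}=\omega^j+u_j\mathbf 1_{S_j}$, with $S_j\subset B_j$, and a site $x\in B_j\setminus S_j$ such that
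$$\lambda_k(\omega^{j+1})\le E<\lambda_k(\omega^{j+1}+u_j\delta_x).$$
For $j<n$, (3.4) gives the induction hypothesis at $j+1$. All the configurations used are admissible, because $\sum_j u_j\le2u$.

At the end, $|\lambda_k(\omega^{n+1})-E|\le u_n$. So the untruncated operator with potential $\omega^{n+1}$ has an eigenvalue within $R^{-M}$ of $E$.

*Step 4. Probability.*

Let $G'$ be the set of $t\in[v,v+u/8]$ such that $t+\sum_{j\in S}u_j\in G$ for every $S\subset\{1,\dots,n\}$. Since $v$ is a density point and $n$ is fixed,
$$|G'|\ge u/8-2^n|[v,v+3u]\setminus G|\ge u/16$$
for large $R$.

Fix the potential outside $B_n$. By Step 3, every point of $(G')^{B_n}$ is carried, by one of at most $2^{n|B_n|}$ fixed translations, to a point of $G^{B_n}$ at which the desired event occurs. The conditional probability of the event is therefore at least
$$(c_02^{-n}u/16)^{|B_n|}\ge e^{-CR^d\log R}\ge e^{-R^{d+1}}.\qquad∎$$

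## 4. Proof of Theorem 2

The set $\Sigma$ is a locally finite union of nondegenerate closed intervals. Take $r_0$ so small that $J_0$ is an interval inside the region where (Loc) holds. If $E_0$ is not a threshold, require also that Lemma 3.2 applies.

For a bounded interval $A\subset\mathbb R$, let
$$I=I_L(A)=\{E\in J_0:L^d(N(E)-N(E_0))\in A\}.$$
This is an interval, and $N(I)=|A\cap S|L^{-d}$ for large $L$.

**Reduction to small tori.** Put $\rho=\lceil\log^2L\rceil$ and $\ell=\lceil\log^3L\rceil$. Place $m=\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$ in $T_L$, and give each one periodic boundary conditions. Their counting measures $X^{(1)},\dots,X^{(m)}$ are independent copies of $X_\ell$. By (3.2),
$$m\,\mathbb EX_\ell(I)\to|A\cap S|. \tag{4.1}$$

Write each trace as a sum over sites. Apply Lemma 3.1 at the sites whose $\rho$-neighbourhood lies in one small cube. At the other sites, use (3.2) and translation invariance. This gives
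$$\mathbb E\Big|X_L(I)-\sum_jX^{(j)}(I)\Big|\le CL^de^{-c\rho}+CL^d\Big(\frac\rho\ell+\frac\ell L\Big)\big(N(I)+e^{-c\ell}\big)\to0.$$

By the Poisson limit theorem for sums of independent rare point processes, it now suffices to prove that, for $A=[-t,t]$ with $t>0$,
$$\mathbb E[X_\ell(I)(X_\ell(I)-1)]=o(1)\,\mathbb EX_\ell(I). \tag{4.2}$$
Indeed, (4.1) and (4.2) imply $m\mathbb P(X_\ell(I)\ge2)\to0$ and $m\mathbb P(X_\ell(I)\ge1)\to|A\cap S|$ for every bounded interval $A$.

So let $A=[-t,t]$. Then $E_0\in I$, and (4.1) gives, for large $L$,
$$\mathbb P(X_\ell(I)\ge1)\le L^{-1/2}. \tag{4.3}$$

**Case 1: $E_0$ is not a threshold.** Apply Lemma 3.2 on $T_\ell$ at the midpoint of $I$, with $R=\lfloor(\log L)^{1/(d+2)}\rfloor$ and $M=(3d+1)(d+2)$. Since $e^{-R^{d+1}}>L^{-1/2}$, the bound (4.3) forces $|I|\le2R^{-M}$. Hence $|I|\ell^d\to0$.

As in [CGK, GK], write $X=X_\ell(I)$ and
$$X(X-1)=\sum_x\langle\delta_x,\mathbf 1_I(H_\ell)\delta_x\rangle(X-1).$$
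By interlacing, $X-1$ is at most the average of $X$ over $\omega_x$. Then (3.1) yields $\mathbb E[X(X-1)]\le C|I|\ell^d\,\mathbb EX$, which proves (4.2).

**Case 2: $E_0$ is a threshold.** Put $\gamma=(\log L)^{-1/(2d)}$. We find $a\le b$ such that
$$I\subset[a-6\gamma,b+6\gamma],\qquad\mu((a-h_+,b-h_-))\le C\gamma^{-1}e^{-c\sqrt{\log L}}. \tag{4.4}$$

If $|I|\le6\gamma$, take $a=b=E_0$.

Otherwise, take $a=\inf I+3\gamma$ and $b=\sup I-3\gamma$. For each $v\in[a-h_+,b-h_-]$ there is $e\in[h_-,h_+]$ with $v+e\in[a,b]$. Comparing (3.3) on $T_\ell$ with (4.3) gives
$$\mu([v-\gamma,v+\gamma])\le e^{-c\gamma^d\log L}=e^{-c\sqrt{\log L}}.$$
Covering $[a-h_+,b-h_-]$ by $C/\gamma$ such intervals proves (4.4).

Now apply Proposition 2.2 on $T_\ell$, with $\delta=6\gamma$ and $K=7d^2$. We have
$$\vartheta\le C\ell^d\gamma^{-1}e^{-c\sqrt{\log L}}+C(\log L)^{-\frac1{2d}+\frac3{7d}}\to0.$$
This proves (4.2), and with it Theorem 2. ∎

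## 5. Arbitrary single-site laws: proof of Theorem 3

Now $(H_0\phi)(x)=2d\phi(x)-\sum_{y\sim x}\phi(y)$. After a shift of the energy, $0\in\operatorname{supp}\mu\subset[0,v_*]$. Put $M_0=4d+v_*+2$.

The function $N$ is continuous and strictly increasing on $[0,4d]$. We use the classical Lifshitz upper bound, valid for every such $\mu$ (see [Ki, §6.2]):
$$N(E)\le\exp(-cE^{-d/2})\qquad\text{for small }E>0. \tag{5.1}$$

For a subset $U$ of $\mathbb Z^d$ or of a torus, let $X_U(E)$ be the number of eigenvalues of $H_U$ that are at most $E$. Put $p_n(E)=\mathbb P(\lambda_1(Q_n)\le E)$. Packing a large torus with pairwise non-adjacent cubes and using min–max gives
$$p_n(E)\le(n+1)^dN(E). \tag{5.2}$$

The normalized ground state $\psi$ of a cube is strictly positive. Its eigenvalue equation gives the Harnack inequality
$$\psi(y)\le M_0\psi(x)\qquad\text{for neighbours }x,y\text{ in the cube}. \tag{5.3}$$

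### 5.1 Proof of part 1

We use the classical nodal domain argument, which also appears in [BiK]. A real second eigenvector of $H_{Q_n}$ is orthogonal to the ground state. So it equals $\phi_+-\phi_-$, where $\phi_\pm\ge0$ are nonzero and have disjoint supports. Since $\langle\phi_+,H\phi_-\rangle\le0$,
$$\langle\phi_\pm,H\phi_\pm\rangle=\lambda_2(Q_n)\|\phi_\pm\|^2+\langle\phi_+,H\phi_-\rangle\le\lambda_2(Q_n)\|\phi_\pm\|^2 .$$
Thus, if $\lambda_2(Q_n)\le E$, there are two disjoint sets of sites such that the potential on either set alone guarantees the event $\mathcal A=\{\lambda_1(Q_n)\le E\}$.

The van den Berg–Kesten–Reimer inequality [BK, Re] states that, on a finite product of finite probability spaces, such a disjoint occurrence has probability at most $\mathbb P(\mathcal A)^2$. This proves the first inequality when $\mu$ has finite support.

In general, round the potential down to a multiple of $2^{-j}$. This gives $\mathbb P(\lambda_2(Q_n)\le E)\le p_n(E+2^{-j})^2$. Let $j\to\infty$ and use (5.2). ∎

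The remaining difficulty in part 2 is that the Wegner estimate is unavailable. Lemmas 5.1 and 5.2 below replace it.

### 5.2 Bad cubes

Let $\Lambda$ be a cube of side at least $r$, or a torus of side greater than $r+1$. Let $0<F\le1$. Call a cube $Q\subset\Lambda$ of side $r$ *bad* if $\lambda_1(Q)\le F$, and let $B$ be the union of the bad cubes. With $C_0=d\pi^2$, we have
$$H_\Lambda+\mathbf 1_B\ge F-C_0r^{-2}. \tag{5.4}$$

To see this, let $\chi_z$ run over the translates of the normalized function proportional to $\prod_i\sin(\pi x_i/(r+1))$ on $\{1,\dots,r\}^d$. Then $\sum_z\chi_z^2=1$. The operator $\sum_z\chi_zH_\Lambda\chi_z$ is $H_\Lambda$ with its hopping multiplied by $\cos(\pi/(r+1))$, so it is at most $H_\Lambda+C_0r^{-2}$. If $\operatorname{supp}\chi_z$ meets $\Lambda\setminus B$, then its intersection with $\Lambda$ lies in a cube of side $r$ in $\Lambda$ that is not bad. Hence $\sum_z\chi_zH_\Lambda\chi_z\ge F\mathbf 1_{\Lambda\setminus B}$, and (5.4) follows.

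By (5.4), $X_\Lambda(F-2C_0r^{-2})\le|B|$. Taking expectations on large tori gives
$$N(F-2C_0r^{-2})\le r^dp_r(F). \tag{5.5}$$

From now on, $r$ is a large integer, and
$$b=6d+7,\qquad a=3bd,\qquad\ell=r^b,\qquad\varepsilon=e^{-r^2}.$$
Call an energy $E>0$ **$r$-sparse** if
$$N(E+2C_0r^{-2})\le r^{-a}.$$
For such $E$, bad cubes are defined with $F=E+2C_0r^{-2}$, which is at most $1$ for large $r$. Then (5.4) reads
$$H_\Lambda+\mathbf 1_B\ge E+C_0r^{-2}. \tag{5.6}$$

We write $O(r^{-\infty})$ for a quantity that is $O(r^{-k})$ for every $k$, uniformly in $r$-sparse $E$. An event of probability $O(r^{-\infty})$ is called *negligible*.

By (5.2) and independence, a cube $\Lambda$ of side at most $\ell$ contains $k$ disjoint bad cubes with probability at most $(\ell^d(r+1)^dr^{-a})^k\le r^{-k}$. Thus, outside a negligible event,
$$\Lambda\text{ contains fewer than }\log r\text{ disjoint bad cubes.} \tag{5.7}$$
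When (5.7) holds, $B$ is covered by fewer than $\log r$ cubes of side $3r$.

**Lemma 5.1.** There is a constant $A$ such that every sufficiently small $E>0$ is $r$-sparse for some $r$ satisfying $N(E)\ge r^{-A}$.

*Proof.* Suppose first that $\mu(\{0\})>0$. Requiring the potential to vanish on a cube of side $CE^{-1/2}$ and using (5.2) gives $N(E)\ge\exp(-CE^{-d/2})$. Take $r=\lfloor\exp(c'E^{-d/2})\rfloor$ with $c'$ small. Then $2C_0r^{-2}\le E$ for small $E$, and $N(2E)\le r^{-a}$ by (5.1). This settles the first case.

Now suppose that $\mu(\{0\})=0$. We first show that, for $r$-sparse $E$,
$$N(E-2C_0\ell^{-2})\le r^{a+2}N(E-r^{-d-5})+O(r^{-\infty}). \tag{5.8}$$

Choose $v=v(r)\to0$ with $v\ge1/r$ and $\mu([0,v])\ge1/r$. Then $\mu([0,2v))\to0$. So, outside a negligible event, every axis-parallel segment of $\lfloor\log r/(2\log M_0)\rfloor$ sites in $Q_\ell$ contains a site with potential at least $2v$.

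Assume this, together with (5.7) and $\lambda_1(Q_\ell)\le E$. By (5.6), the ground state satisfies $\|\mathbf 1_B\psi\|^2\ge C_0r^{-2}$. Since $|B|\le(3r)^d\log r$, some site $x$ has $\psi(x)^2\ge r^{-d-3}$. By (5.3), there is a site $y$ with $\omega_y\ge2v$ and $\psi(y)^2\ge r^{-d-4}$.

By the variational principle, replacing $\omega_y$ by any value in $[0,v]$ gives $\lambda_1(Q_\ell)\le E-r^{-d-5}$. An independent resampling of $\omega_y$ does this with probability at least $1/r$. Summing over the possible sites $y$, we obtain
$$p_\ell(E)\le r\ell^dp_\ell(E-r^{-d-5})+O(r^{-\infty}).$$
Together with (5.2) and (5.5), both at side length $\ell$, this proves (5.8).

Put $D=d+6$ and $r_k=2^{D^k}$. For large $k$, define $E_k$ by $N(E_k)=r_k^{-a}$, and consider the statement
$$E_k-E_{k+1}\ge1/r_k. \tag{$G_k$}$$

It holds for infinitely many $k$. Otherwise $E_k\le\sum_{j\ge k}1/r_j\le2/r_k$ for all large $k$, and $N(E_k)=r_k^{-a}$ would contradict (5.1).

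Next, $(G_k)$ implies $(G_{k+1})$ for large $k$. Indeed, take $r=r_k$. By $(G_k)$, the energy $E=E_{k+1}+2C_0\ell^{-2}$ is $r$-sparse. Also $E-r^{-d-5}\le E_{k+1}-1/r_{k+1}$. Hence (5.8) gives
$$N(E_{k+1}-1/r_{k+1})\ge\tfrac12r^{-aD-a-2}>r^{-aD^2}=N(E_{k+2}),$$
which implies $(G_{k+1})$.

So $(G_k)$ holds for all large $k$. Given a small $E$, choose $k$ with $E_{k+2}<E\le E_{k+1}$. Then $E$ is $r_k$-sparse and $N(E)\ge r_k^{-aD^2}$. ∎

### 5.3 Relative anticoncentration

The next lemma is in the spirit of the Sperner argument of Bourgain and Kenig [BoK]. Here the bound must be small relative to the small probability $p_n(E)$. We obtain it from an inequality of Margulis–Russo type.

**Lemma 5.2.** If $E$ is $r$-sparse and $r\le n\le\ell$, then
$$p_n(E+\varepsilon)-p_n(E)\le Cr^{-d/4}(\log r)\,p_n(E)+O(r^{-\infty}).$$

*Proof.* Fix $v_1<v_2$ such that $q_1=\mu([0,v_1])>0$ and $q_2=\mu([v_2,v_*])>0$. Put
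$$f=q_1^{-1}\mathbf 1_{[0,v_1]}-q_2^{-1}\mathbf 1_{[v_2,v_*]}.$$
This function is bounded and has mean zero under $\mu$.

Cover $Q_n$ by cubes $W\subset Q_n$ of side $r$, with each site in at most $2^d$ of them. Let $\psi$ be the ground state of $Q_n$, and define
$$\begin{aligned}
\mathcal D_W&=\{\lambda_1(Q_n)\le E,\ W\cap B\ne\emptyset\},\\
\mathcal S_W&=\{E<\lambda_1(Q_n)\le E+\varepsilon,\ W\cap B\ne\emptyset,\ \min\nolimits_W\psi^2\ge\varepsilon/(v_2-v_1)\}.
\end{aligned}$$
These two events are disjoint, and $\mathcal D_W$ is preserved when the potential is lowered.

Suppose $E<\lambda_1(Q_n)\le E+\varepsilon$. By (5.6), some $x\in B$ has $\psi(x)^2\ge(C_0r^{-2}-\varepsilon)\ell^{-d}$. By (5.3), $\psi^2\ge e^{-Cr}$ on any $W$ containing $x$. So, for large $r$, some $\mathcal S_W$ occurs.

We claim that, for each $x\in W$,
$$q_2^{-1}\,\mathbb P(\mathcal S_W,\ \omega_x\ge v_2)\le\mathbb E[\mathbf 1_{\mathcal D_W}f(\omega_x)]. \tag{5.9}$$
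Condition on all the other variables. The right side becomes
$$\mathbb P(\mathcal D_W\mid\omega_x\le v_1)-\mathbb P(\mathcal D_W\mid\omega_x\ge v_2),$$
which is nonnegative by monotonicity. If no value $\omega_x\ge v_2$ produces $\mathcal S_W$, this suffices.

If some such value does, then lowering it into $[0,v_1]$ lowers $\lambda_1(Q_n)$ by at least $(v_2-v_1)\psi(x)^2\ge\varepsilon$, and so produces $\mathcal D_W$. The first conditional probability is then $1$. By disjointness, the difference is at least $\mathbb P(\mathcal S_W\mid\omega_x\ge v_2)$. This proves (5.9).

By Hoeffding's inequality, outside a negligible event, at least $q_2r^d/2$ sites of $W$ have $\omega_x\ge v_2$, and $\sum_{x\in W}f(\omega_x)\le r^{3d/4}$. Summing (5.9) over $x\in W$ therefore gives
$$\mathbb P(\mathcal S_W)\le2r^{-d/4}\,\mathbb P(\mathcal D_W)+O(r^{-\infty}).$$
Under (5.7), at most $C\log r$ of the cubes $W$ meet $B$. Hence $\sum_W\mathbb P(\mathcal D_W)\le C(\log r)p_n(E)+O(r^{-\infty})$. Summing over $W$ finishes the proof. ∎

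### 5.4 Decoupling

For $L\ge\ell^2$, place $m=\lfloor L/(\ell+1)\rfloor^d$ pairwise non-adjacent cubes $Q^{(j)}$ of side $\ell$ in $T_L$, on a grid of period $\ell+1$. Put
$$Z(E)=\sum_j\mathbf 1_{\{\lambda_1(Q^{(j)})\le E\}}.$$
By min–max, $Z(E)\le X_{T_L}(E)$.

**Lemma 5.3.** Fix $A'$. As $r\to\infty$, uniformly over $L\ge\ell^2$ and over $r$-sparse $E$ with $N(E)\ge r^{-A'}$,
$$\mathbb E[X_{T_L}(E)-Z(E)]=o(1)\,L^dN(E),\qquad p_\ell(E)=(1+o(1))\,\ell^dN(E).$$

*Proof.* Let $\rho=r^5$, and let $U$ be the $\rho$-neighbourhood of $B\subset T_L$. A nearest-neighbour path of length $\rho$ starting outside $U$ does not reach $B$. Hence
$$\mathbf 1_{U^c}(M_0-H_L)^\rho=\mathbf 1_{U^c}(M_0-H_L-\mathbf 1_B)^\rho.$$
Let $P=\mathbf 1_{(-\infty,E]}(H_L)$. Multiply on the right by $(M_0-H_L)^{-\rho}P$ and use (5.6). This gives
$$\|\mathbf 1_{U^c}P\|\le\Big(1-\frac{C_0r^{-2}}{M_0-E}\Big)^\rho\le e^{-cr^3}.$$

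So restriction to $U$ is injective on the range of $P$, and the restricted vectors have Rayleigh quotient at most $E+Ce^{-cr^3}\le E+\varepsilon$. Therefore $X_{T_L}(E)\le X_U(E+\varepsilon)$.

The operator $H_U$ is a direct sum over the connected components of $U$. It follows that
$$X_{T_L}(E)\le\sum_jX_{Q^{(j)}}(E+\varepsilon)+Y, \tag{5.10}$$
where $Y$ counts the sites of those components $U'$ that lie in no single $Q^{(j)}$ and satisfy $\lambda_1(U')\le E+\varepsilon$.

*Estimate of $Y$.* Let $\Lambda_x$ be a cube of side $r^6$ centred, up to rounding, at $x$. If $x\in U$ and its component leaves $\Lambda_x$, then $\Lambda_x$ contains at least $cr^6/\rho=cr$ disjoint bad cubes. This event is negligible by (5.7).

Otherwise, $x$ can be counted in $Y$ only if $\Lambda_x$ lies in no single $Q^{(j)}$ and $\lambda_1(\Lambda_x)\le E+\varepsilon$. The first condition holds for a fraction at most $Cr^6/\ell$ of the sites. By Lemma 5.2 and (5.2), the second has probability at most $Cr^{6d}N(E)+O(r^{-\infty})$. Since $\ell=r^{6d+7}$ and $N(E)\ge r^{-A'}$,
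$$\mathbb EY\le L^d\big(Cr^{-1}N(E)+O(r^{-\infty})\big)=o(1)\,L^dN(E).$$

*Estimate of the sum.* By part 1 of the theorem, Lemma 5.2 and (5.2),
$$\mathbb EX_{Q_\ell}(E+\varepsilon)\le p_\ell(E+\varepsilon)+\ell^dp_\ell(E+\varepsilon)^2\le p_\ell(E)+o(1)\,\ell^dN(E).$$
Here we used $\ell^{2d}N(E)\le\ell^{2d}r^{-a}\to0$.

Since $\mathbb EZ(E)=mp_\ell(E)$, inserting these two estimates into (5.10) proves the first assertion. For the second, divide the first by $L^d$ and let $L\to\infty$ with $r$ and $E$ fixed. This gives $N(E)-(\ell+1)^{-d}p_\ell(E)=o(1)N(E)$. ∎

### 5.5 Proof of part 2

Fix $0<t_1<\dots<t_k$, and define $e_i=e_i(L)$ by $N(e_i)=t_iL^{-d}$. The number of unfolded eigenvalues in $[0,t_i]$ is $X_{T_L}(e_i)$.

Apply Lemma 5.1 to $e_k$. It gives $r=r(L)$ with $r^{-A}\le t_kL^{-d}\le r^{-3bd}$. In particular $r\to\infty$, and $L\ge\ell^2$ for large $L$. All the $e_i$ are $r$-sparse, and $N(e_i)\ge r^{-A-1}$ for large $L$. By Lemma 5.3,
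$$\mathbb P\big(X_{T_L}(e_i)=Z(e_i)\text{ for all }i\big)\to1,\qquad m\,p_\ell(e_i)\to t_i.$$

The $m$ variables $\lambda_1(Q^{(j)})$ are i.i.d., and $m\to\infty$. So the counts
$$Z(e_1),\ Z(e_2)-Z(e_1),\ \dots,\ Z(e_k)-Z(e_{k-1})$$
are multinomial and converge to independent Poisson variables with means $t_1,\ t_2-t_1,\ \dots,\ t_k-t_{k-1}$. This proves the result on the torus.

Finally, all the $Q^{(j)}$ lie in one cube $Q_{L-1}\subset T_L$, so $Z\le X_{Q_{L-1}}\le X_{T_L}$. The result for cubes follows. ∎
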